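\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\DeclareMathOperator{\Mod}{Mod}

\title{Hopf Deplumbing is Decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We describe an algorithm that decides whether an open book destabilises, and whether it is a non-trivial Murasugi sum. The same method computes the exact translation distance of a mapping class in the arc complex and in the curve complex.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a compact connected oriented surface and let $\Mod(\Sigma)$ be its mapping class group, relative to the boundary. If the boundary is non-empty, a pair $(\Sigma,\phi)$ with $\phi \in \Mod(\Sigma)$ is called an open book. It is a positive or negative Hopf stabilisation of $(\Sigma',\phi')$ if $\Sigma$ is the union of $\Sigma'$ and a $1$-handle, and $\phi=D_c^{\pm 1}\phi'$, where $D_c$ is the Dehn twist along a curve $c$ that meets the cocore of the handle once. More generally, $(\Sigma,\phi)$ is a Murasugi sum of $(\Sigma_1,\phi_1)$ and $(\Sigma_2,\phi_2)$ if $\phi=\phi_1\phi_2$ and $\Sigma$ is the union of $\Sigma_1$ and $\Sigma_2$ along a $2n$-gon whose sides lie alternately in $\partial \Sigma_1$ and $\partial \Sigma_2$. The sum is non-trivial if neither surface is a disc. For fibre surfaces in the $3$-sphere, these are the usual operations of Hopf plumbing and Murasugi sum~\cite{St,Ga}.

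Giroux and Goodman proved that all fibre surfaces in the $3$-sphere are related by Hopf plumbing and deplumbing~\cite{GG}. The inverse operation cannot be avoided~\cite{MM}, and there are even planar open books of the tight $3$-sphere that do not destabilise at all~\cite{EL}. Our first result solves the resulting recognition problem.

\begin{theorem} There is an algorithm that takes an arbitrary open book and decides whether it is a positive Hopf stabilisation, whether it is a negative Hopf stabilisation, and whether it is a non-trivial Murasugi sum.
\end{theorem}

The analogous problem for the Markov destabilisation of closed braids was solved by McCool~\cite{Mc}; see also Menasco~\cite{Me}. For open books, there is a well-known criterion: a Hopf band can be split off along a suitable arc that is disjoint from its image~\cite{Go,EL}. This does not reduce the problem to a finite search. Indeed, Misev showed that a fibre surface may contain infinitely many such arcs, even up to the action of the monodromy~\cite{Mi}. As far as we know, no general procedure was available to certify that there is none.

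Baader and Dehornoy extended the criterion to chains of $n$ positive Hopf bands, which they call $n$-plumbing summands~\cite{BD}. Their version becomes effective as well.

\begin{corollary} The size of the largest positive $n$-plumbing summand of an open book with right-veering monodromy is computable.
\end{corollary}

The translation distance of $\phi$ is the minimum of $d(v,\phi(v))$, where $v$ runs through the vertices of the curve complex or of the arc complex. It was introduced by Bachman and Schleimer for surface bundles~\cite{BS}, and by Saito and Yamamoto for open books~\cite{SY}. In the curve complex, one can compute the distance between two given vertices, as well as the stable translation length $\lim d(v,\phi^n(v))/n$, see~\cite{BMM,BW} and the references there. Neither computation involves a minimum over all vertices.

\begin{theorem} Let $\chi(\Sigma)<0$; the surface $\Sigma$ may be closed. There is an algorithm that takes $\Sigma$ and $\phi \in \Mod(\Sigma)$ and computes the translation distance of $\phi$ in the curve complex and in the arc complex, whenever that complex is non-empty and connected.
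\end{theorem}

Both theorems follow from one statement about matching arcs and curves, which we formulate in the next section. Its proof occupies Sections~3 to~6. We split the problem into a finite collection of word equations, and solve these with an algorithm of Dahmani and Guirardel~\cite{DG}. The strategy of passing to a free group by means of canonical words goes back to Rips and Sela~\cite{RS}. In our setting, the letters are saddle connections of a flat structure in which $\phi$ is affine, and disjointness keeps the alphabet bounded.

\section{Plumbing as a matching problem}

Theorem~1 and Corollary~1 are obvious for discs and annuli, so we assume $\chi(\Sigma)<0$ from now on. Fix a finite set of base points on $\partial \Sigma$, with at least one on each component. All arcs and curves are simple, oriented and essential, that is, not homotopic to a point or into the boundary. Arcs end at base points. A \emph{system} is a finite family of arcs and curves that are disjoint except at base points. We allow parallel arcs in a system. We allow two parallel curves only if they bound an annulus lying to the right of both. By the classification of surfaces, the systems with a given number of members fall into finitely many $\Mod(\Sigma)$-orbits, and one can list representatives.

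A \emph{matching problem} consists of $\phi \in \Mod(\Sigma)$, systems $C_1,\ldots,C_k$, and finitely many conditions of the form
\begin{equation} \label{cond}
f_i(\alpha)=\phi^r f_j(\beta), \qquad \alpha \in C_i, \quad \beta \in C_j, \quad r \in \{0,1\},
\end{equation}
on unknown elements $f_1,\ldots,f_k \in \Mod(\Sigma)$. Here $\alpha$ and $\beta$ are two curves or two arcs, and equality stands for oriented isotopy. In the case of arcs, each condition specifies whether the endpoints are fixed or may slide along the boundary.

\begin{theorem} There is an algorithm that takes a surface $\Sigma$ and a matching problem on $\Sigma$, and decides whether it has a solution.
\end{theorem}

\begin{proof}[Proof of Theorem~1]
An open book is a positive or negative stabilisation exactly when there are an arc $I$ with distinct endpoints and a curve $c$ crossing $I$ once, such that
$$\phi(I)=D_c^{\pm 1}(I)$$
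relative to the endpoints. Indeed, this equation says that $D_c^{\mp 1}\phi$ is supported in the surface cut along $I$. Choose two base points on each boundary component. We may move the ends of $I$ to base points by an isotopy supported in a collar on which $\phi$ is the identity. There are then finitely many pairs $(I,c)$ up to $\Mod(\Sigma)$. For each of them, the arcs $I$ and $J=D_c^{\pm 1}(I)$ can be drawn with disjoint interiors, so they form a system. We apply Theorem~3 to the single condition $f(J)=\phi f(I)$, with fixed endpoints.

Next, consider a decomposition $\Sigma=\Sigma_1 \cup \Sigma_2$ along a $2n$-gon $P$. Suppose that $n \geq 2$ and that a component of $\Sigma \setminus P$ is a disc adjacent to only one side of $P$. Then we absorb that disc into $P$ and merge the two neighbouring sides. This lowers $n$ and does not change the two subgroups $\Mod(\Sigma_i) \subset \Mod(\Sigma)$. If there is no such disc, at most $n$ components of $\Sigma \setminus P$ are discs, whence
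$$\chi(\Sigma) \leq 1+n-2n.$$
We may therefore assume $n \leq 1-\chi(\Sigma)$. After choosing sufficiently many base points and moving the corners of $P$ there, we are left with a finite list of non-trivial decompositions, up to $\Mod(\Sigma)$.

Fix one of them. Let $A_i$ consist of the sides of $P$ lying in $\partial \Sigma_i$, together with arcs that cut the complement of $\Sigma_i$ into discs; inessential arcs are discarded. By the Alexander method~\cite{FM}, a mapping class is supported in $\Sigma_i$ if and only if it fixes all arcs of $A_i$. The union $A_1 \cup A_2$ is a system. Take two copies of it, with the conditions
$$f_2(\alpha)=f_1(\alpha) \quad (\alpha \in A_1), \qquad f_2(\beta)=\phi f_1(\beta) \quad (\beta \in A_2),$$
again with fixed endpoints. They express that the two factors of
$$f_1^{-1}\phi f_1=(f_1^{-1}f_2)(f_2^{-1}\phi f_1)$$
are supported in $\Sigma_1$ and $\Sigma_2$. Thus a solution exists precisely if $(\Sigma,\phi)$ is a Murasugi sum along a decomposition of the chosen type.
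\end{proof}

\begin{proof}[Proof of Corollary~1]
According to Theorem~1 of~\cite{BD}, a right-veering open book has a positive $n$-plumbing summand exactly when there is an arc $I$ for which $I,\phi(I),\ldots,\phi^n(I)$ are homologically independent and can be isotoped to have disjoint interiors. In particular, $n \leq b_1(\Sigma)$. For each such $n$, list the orbits of homologically independent systems $I_0,\ldots,I_n$ with the same two endpoints, and impose the conditions $f(I_{l+1})=\phi f(I_l)$ for $0 \leq l<n$.
\end{proof}

\begin{proof}[Proof of Theorem~2]
There are two conventions for the arc complex, with fixed or with sliding endpoints. The argument covers both. The translation distance is zero if some arc or curve is mapped to itself or to its reverse. We test this with the conditions $f(\alpha)=\phi f(\alpha)$ and $f(\beta)=\phi f(\alpha)$, one at a time, on systems consisting of $\alpha$ and a reversed parallel copy $\beta$.

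For $d \geq 1$, consider an edge path $v_0,v_1,\ldots,v_d=\phi(v_0)$ in the complex. Orient $v_0,\ldots,v_{d-1}$ arbitrarily, and $v_d$ by means of $\phi$. Each pair $(v_{i-1},v_i)$ is the image under some $f_i$ of a system $(\alpha_i,\beta_i)$, taken from a finite list representing all edges of the complex. Hence such a path exists if and only if one of finitely many problems
$$f_i(\beta_i)=f_{i+1}(\alpha_{i+1}) \quad (1 \leq i<d), \qquad f_d(\beta_d)=\phi f_1(\alpha_1)$$
has a solution. We try $d=1,2,\ldots$ until this happens.
\end{proof}

\section{Equations for paths}

A twisted equation in a free group $F$ has the form $\psi_1(x_1)\cdots\psi_n(x_n)=1$, where the $\psi_i$ are given automorphisms and the $x_i$ are constants, unknowns, or inverses of unknowns. A rational constraint confines an unknown to the image in $F$ of a given regular language. We use the following extension of Makanin's theorem~\cite{Ma}.

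\begin{theorem}[Dahmani--Guirardel~\cite{DG}] Suppose given a finite basis of a free group $F$, a finite set $\Phi$ of automorphisms generating a finite subgroup of $\operatorname{Out}(F)$, and finitely many equations twisted by elements of $\Phi$, with rational constraints. There is an algorithm that decides from these data whether a solution exists.
\end{theorem}

The theorem applies to unknown edge paths in a finite graph $X$, connected or not, as follows. Let $F(X)$ be the free group on the edges of $X$. Two paths with the same endpoints are homotopic if and only if they agree in $F(X)$. The paths with prescribed endpoints in a prescribed subgraph form a rational subset, the subgraph serving as an automaton. If the endpoints of an unknown are not prescribed, we try all possibilities. Finally, an automorphism of finite order of the groupoid of paths in $X$ induces an automorphism of finite order of $F(X)$.

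Mapping classes can be described by equations because of the following classical fact.

\begin{lemma} Let $S$ be a compact connected oriented surface with $\chi(S)<0$. A map $S \to S$ of degree one that is the identity on $\partial S$ is homotopic to a homeomorphism, relative to $\partial S$.
\end{lemma}

\begin{proof} A map of degree one is surjective on fundamental groups. Since $\pi_1(S)$ is Hopfian, the map induces an isomorphism. Now apply Nielsen's theorem (\cite{He}, Theorem~13.1).
\end{proof}

Let $T \subset \Sigma$ be a finite graph containing $\partial \Sigma$, whose faces are discs and whose vertices on $\partial \Sigma$ are the base points. Let $C$ be a system. Extend $C \cup \partial \Sigma$ to a second graph $\Gamma$ of the same kind. We set up equations for a map $x:\Gamma \to T$ that is the identity on $\partial \Sigma$ and sends all interior vertices to one chosen vertex of $T$. There is one unknown path for each interior edge of $\Gamma$. For each face $\Delta$ of $T$, let $r_\Delta$ be its oriented boundary loop, and introduce one more unknown path $z_\Delta$. Distribute the faces of $T$ among the faces of $\Gamma$ in any way, and require
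\begin{equation} \label{faces}
x(\partial E)=\prod_{\Delta \text{ assigned to } E} z_\Delta r_\Delta z_\Delta^{-1}
\end{equation}
for every face $E$ of $\Gamma$, with the factors in a fixed order. A family of paths $(x(\gamma))_{\gamma \in C}$ is called a \emph{reading} of $C$ in $T$ if it comes from a solution of~\eqref{faces}, for one of the finitely many distributions.

In the next lemma, homotopies are free for curves and fix the endpoints of arcs.

\begin{lemma} \quad
\begin{enumerate}
\item For every reading $x$, there is $g \in \Mod(\Sigma)$ such that $x(\gamma)$ is homotopic to $g(\gamma)$ in $\Sigma$, for all $\gamma \in C$.
\item Let $g$ be a homeomorphism representing an element of $\Mod(\Sigma)$, such that $g(C)$ lies in a regular neighbourhood of $T$. Then there is a reading $x$ such that $x(\gamma)$ is homotopic to $g(\gamma)$ within that neighbourhood, for all $\gamma \in C$.
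\end{enumerate}
\end{lemma}

\begin{proof} For the first item, equation~\eqref{faces} provides an extension of $x$ over $E$ that covers each face assigned to $E$ once. The resulting map $\Sigma \to \Sigma$ has degree one, and Lemma~1 applies.

For the second item, choose a point in each face of $T$, away from $g(\Gamma)$ and from the neighbourhood. The complement of these points retracts to $T$. Compose $g|_\Gamma$ with the retraction, and drag the interior vertices to the chosen vertex. Assign $\Delta$ to $E$ if its point lies in $g(E)$. The boundary of a punctured disc is a product of conjugates of loops around the punctures, in any given order. This is equation~\eqref{faces}.
\end{proof}

\section{Straightening arcs and curves}

By the Nielsen--Thurston classification~\cite{FM}, $\phi$ preserves a family of disjoint annuli, including a collar of every boundary component, such that each complementary component $Z$ has negative Euler characteristic and a periodic or pseudo-Anosov first return map. We call $Z$ a \emph{block}. Collapsing each of its boundary circles to a point, called a puncture, gives a closed surface $\widehat Z$.

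The surfaces $\widehat Z$ carry flat cone metrics in which $\phi$ is represented by an affine map. Each of them has a non-empty finite set of marked points, consisting of the punctures and of cone points of angle greater than $2\pi$. The metric is smooth elsewhere, and $\phi$ permutes the marked points. In the pseudo-Anosov case, the metric is given by the invariant foliations. In the periodic case, we pull it back from the quotient by the first return map. On that quotient, mark the images of the punctures and the branch points, or one arbitrary point if there are none. The orbifold Euler characteristic is negative. Hence the Gauss--Bonnet formula can be satisfied with positive angles at the punctures, and with an angle greater than $2\pi/p$ at every other marked point, where $p \geq 1$ is its order. By Troyanov's theorem~\cite{Tr}, any positive angles satisfying that formula are realised by a flat metric.

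Now replace every marked point by its circle of directions. This turns $\widehat Z$ into a compact surface, which we call a \emph{flat piece}. The surface $\Sigma$ is the union of the flat pieces, the annuli, and discs capping the circles that do not come from punctures. We represent $\phi$ by a homeomorphism that is affine on the flat pieces and conical on the caps.

Choose a finite $\phi$-invariant set $V$, consisting of the base points, the centres of the caps, and at least one point on every boundary circle of every flat piece. On pseudo-Anosov pieces, the horizontal directions will do. Let $T_0$ be the graph with vertex set $V$ formed by these circles, by $\partial \Sigma$, and by the radii of the caps that end in $V$. Then $\phi$ acts on $T_0$ as a graph automorphism.

The algorithm needs this decomposition, the action of $\phi$ on $T_0$ and on the paths in each flat piece and annulus, and the flat structure of the pseudo-Anosov pieces, with real algebraic coordinates. These data are computable, see Bestvina--Handel~\cite{BH}. Alternatively, they have finite descriptions that can be verified, so they can be found by exhaustive search. The metrics on periodic pieces will only be used in the proof.

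A \emph{saddle connection} is a straight segment between marked points, with no marked point in its interior. We view it as a path between points of $V$, by sliding each end backwards along the oriented boundary of the flat piece until it lies in $V$. A \emph{crossing} is a homotopy class of paths in an annulus, joining points of $V$ on opposite sides. A \emph{letter} is an oriented edge of $T_0$, saddle connection or crossing. The map $\phi$ permutes the letters.

We associate a word $w(\gamma)$ in these letters with every arc $\gamma$, and a cyclic word with every curve. If $\gamma$ is isotopic to the core of an annulus, $w(\gamma)$ is the boundary circle on its left. Otherwise, put $\gamma$ in minimal position with respect to the annuli, and replace each of its components in a block by a flat geodesic. Geodesics are taken in the completed universal cover of $\widehat Z$ minus the punctures, which is a CAT(0) space; compare~\cite{MT}, Section~2. The geodesic is unique, unless it is closed and belongs to a maximal flat cylinder. In that case we take the left boundary of the cylinder. We obtain a sequence of saddle connections.

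A lift of $\gamma$ to the universal cover of $\Sigma$ determines lifts of all these saddle connections. Two consecutive ones end on a common lift of a cap, of a circle, or of an annulus, the last case occurring when $\gamma$ crosses that annulus. We join them by two radii, by a reduced path in the circle, or by a crossing, respectively. For an arc, we also add crossings of the collars at the beginning and at the end. There is no choice in any of these steps. The resulting word $w(\gamma)$ represents $\gamma$, depends only on its isotopy class, and satisfies
\begin{equation} \label{equiv}
w(\phi(\gamma))=\phi(w(\gamma))
\end{equation}
letter by letter. Sliding the endpoints of an arc affects only the first and the last letter.

A \emph{frame} is a graph $T \subset \Sigma$ with vertex set $V$ that contains $T_0$ and whose faces are discs, subject to the following rules. The edges outside $T_0$, called \emph{free} edges, lie in the annuli and flat pieces. Those in an annulus represent distinct crossings. Every face in a flat piece has exactly three free sides, counted with multiplicity. A frame is \emph{straight} if its free edges in every flat piece are the saddle connections of a decomposition into Euclidean triangles.

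A frame has at most $|V|$ free edges in each annulus, and $-3\chi(Y)$ in each flat piece $Y$. Thus there are only finitely many frames up to orientation preserving homeomorphisms that fix $T_0$ pointwise. We compute a list $\mathcal T$ of representatives.

\begin{lemma} For every system $C$ there is a straight frame $T$ whose edges include the letters of all the words $w(\gamma)$, $\gamma \in C$. Moreover, after an isotopy, $C$ lies in a regular neighbourhood of $T$, within which each $\gamma \in C$ is homotopic to $w(\gamma)$.
\end{lemma}

\begin{proof} Put $C$ in minimal position with respect to the annuli. Curves isotopic to the core of an annulus are placed next to the circle on their left. The rest of $C$ meets each block in disjoint essential arcs and curves. These can be isotoped, staying disjoint, so that they run arbitrarily close to their flat geodesics. To see this standard fact, modify the metric in small discs around the marked points, so that it becomes smooth and non-positively curved, with cusps at the punctures. Geodesics of disjoint simple arcs and curves in this metric are simple, and disjoint or equal. They converge to flat geodesics as the discs shrink. Parallel components are placed side by side, in their given order. If a curve belongs to a flat cylinder, no other geodesic crosses that cylinder, so we can move the curve to its left boundary. Our convention on parallel curves ensures that they move away from each other. We extend the isotopy over the annuli.

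In particular, the saddle connections that occur are embedded and pairwise disjoint, away from their ends. Complete them to a maximal family of this kind, which cuts each $\widehat Z$ into Euclidean triangles. Then slide their ends to $V$, dragging $C$ along. Sliding preserves the cyclic order on each circle, so it creates no intersections. Inside each cap, push the strands of $C$ towards the radii. Inside each annulus, the strands passing from one side to the other are disjoint and represent the crossings of the words $w(\gamma)$. Gather the strands that represent the same crossing along a single edge. If an annulus is not crossed, add an arbitrary crossing. This produces the required frame.
\end{proof}

\section{Realising patterns}

Fix a matching problem. A \emph{pattern} consists of frames $T_1,\ldots,T_k \in \mathcal T$ and, for each condition $\kappa$ of the form~\eqref{cond}, of a subgraph $T_0 \subset S_\kappa \subset T_j$ and an injective graph morphism
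$$s_\kappa: S_\kappa \to T_i.$$
We require that $s_\kappa$ acts like $\phi^r$ on the vertices and oriented edges of $T_0$, and sends free edges in a flat piece or annulus $Y$ to free edges in $\phi^r(Y)$. There are finitely many patterns.

A \emph{realisation} of a pattern is a family of orientation preserving homeomorphisms $h_1,\ldots,h_k$ of $\Sigma$ that fix $T_0$ pointwise and satisfy
\begin{equation} \label{real}
h_i(s_\kappa(e))=\phi^r h_j(e)
\end{equation}
for all conditions $\kappa$ and all free edges $e$ of $S_\kappa$. Equality means homotopy with fixed endpoints, inside the relevant flat piece or annulus. A realisation is straight if all the frames $h_i(T_i)$ are straight.

\begin{proposition} There is an algorithm that accepts or rejects any given pattern, in such a way that
\begin{enumerate}
\item every accepted pattern has a realisation,
\item every pattern with a straight realisation is accepted.
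\end{enumerate}
\end{proposition}

\begin{proof} The restrictions of the $h_i$ to different flat pieces and annuli can be chosen independently, and the caps play no role. We may therefore treat one $\phi$-orbit of annuli or flat pieces at a time. Let $Y$ be the union of that orbit.

On an annulus, each $h_i$ is isotopic to a power of the Dehn twist. Conditions~\eqref{real} are linear equations over $\Z$ in the exponents, which we can solve.

For flat pieces, introduce an unknown path $u=h_i(e)$ in $Y$, with the same endpoints as $e$, for every $i$ and every free edge $e$ of $T_i$ in $Y$. We impose two kinds of equations. The \emph{face equations} say that the boundary of every face of $T_i$ in $Y$ is mapped to a trivial loop. Each of them involves three unknowns, along with edges of $T_0$ as constants. The \emph{matching equations} are those of~\eqref{real}. Up to reversing orientations, they have the form $u'=\phi^r(u)$. A realisation provides a solution. Conversely, a solution defines self-maps of the components of $Y$ that are the identity on the boundary, hence of degree one. Lemma~1 turns these into a realisation on $Y$.

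The paths in $Y$ between points of $V$ are the paths in a spine with vertex set $V \cap Y$. If $\phi$ has finite order on $Y$, Theorem~4 therefore decides whether the equations have a solution.

It remains to treat the pseudo-Anosov case, where we have to remove the twisting. Normalise the flat structure so that every component of $Y$ has area at most one, and so that $\phi$ multiplies horizontal lengths by $\lambda>1$ and vertical lengths by $\lambda^{-1}$, on all of $Y$. No saddle connection is horizontal or vertical, since its orbit would contain arbitrarily short ones. So we can write its width and height as
$$a\lambda^{t} \quad \text{and} \quad a\lambda^{-t}.$$
We call $a>0$ the \emph{size} and $t \in \R$ the \emph{tilt}. The map $\phi$ preserves the size and adds one to the tilt. Bounds on $a$ and $|t|$ bound the length, so they confine a saddle connection to a computable finite set. Since every orbit contains a member with $|t| \leq 1$, we can also compute a lower bound $a_0>0$ for all sizes.

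Two sides of a Euclidean triangle of area at most one, with sizes $a,a'$ and tilts $t,t'$, satisfy
\begin{equation} \label{area}
aa' \left( \lambda^{|t-t'|}-\lambda^{-|t-t'|} \right) \leq 2,
\end{equation}
because the left hand side is at most the absolute value of their determinant. Let $N$ be the number of unknowns. From~\eqref{area} and $a,a' \geq a_0$, we compute integers $D \geq 1$ and $A$ such that
\begin{equation} \label{bounds}
|t-t'| \leq D, \qquad \text{and} \qquad a,a' \leq A \quad \text{whenever } |t-t'| \geq 1/N.
\end{equation}

Suppose that there is a straight realisation. Then the equations have a solution by saddle connections, in which the three values in each face equation are the sides of a triangle of area at most one. Call two unknowns linked if they occur in a common equation. The tilts of linked unknowns differ by at most $D$. Choose $m \geq 1$ such that $\phi^m$ fixes all vertices and oriented edges of $T_0$. Applying a power of $\phi^m$ to all the values in one connected component of the linking relation gives another solution of the same kind. We may thus assume that all tilts satisfy
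$$|t| \leq B=m+ND.$$

The tilts cut the circle $\R/\Z$ into at most $N$ intervals, one of which has length at least $1/N$. Let $\tau \in [0,1)$ represent an interior point of that interval. Define the \emph{level} of an unknown to be $\ell=\lfloor t-\tau \rfloor$. Then $|\ell| \leq B+1$, and each matching equation $u'=\phi^r(u)$ implies $\ell'=\ell+r$. If two unknowns have different levels, a lift of the whole interval lies between their tilts, so these differ by at least $1/N$. Call a face \emph{mixed} if its three unknowns are not all at the same level. In a mixed face, each unknown differs in level from one of the other two. By~\eqref{bounds}, all three values have size at most $A$. Hence they belong to a computable finite set $L$, containing all saddle connections with $a \leq A$ and $|t| \leq B$.

We can now describe the test. Run through all assignments of integer levels $|\ell| \leq B+1$ to the unknowns, with $\ell'=\ell+r$ for every matching equation. For each of them, run through all ways of prescribing values in $L$ for the unknowns of the mixed faces, with the right endpoints, such that the equations of these faces hold. Substitute
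$$u=\phi^{\ell}(v)$$
for each unknown $u$ of level $\ell$. The matching equations turn into $v'=v$, and prescribed values for $u$ turn into prescribed values for $v$. In every remaining face equation, the three unknowns share a level $\ell$. Applying $\phi^{-\ell}$ turns it into an untwisted equation for the new unknowns. Thus all twisting has disappeared, and Theorem~4 applies. We accept if one of these finitely many sets of equations has a solution.

Any such solution gives a solution of the original equations, hence a realisation on $Y$. Conversely, we have just seen that a straight realisation leads to acceptance.
\end{proof}

The choice of $\tau$ by the pigeonhole principle is similar to a step in the construction of canonical representatives in~\cite{RS}.

\section{The algorithm}

Given a condition $\kappa$, we write $x \sim y$ for two paths in a frame if they are related in that graph in the way prescribed by $\kappa$. For curves, this means that $x$ and $y$ are closed and $x=zyz^{-1}$ for some path $z$. For arcs with fixed endpoints, it means $x=y$. For arcs with sliding endpoints, it means $x=pyq$, where $p$ and $q$ are paths in the collars of $\partial \Sigma$.

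A pattern is \emph{readable} if there are readings $x_i$ of $C_i$ in $T_i$ and, for each condition $\kappa$ of the form~\eqref{cond}, a path $y_\kappa$ in $S_\kappa$ with
\begin{equation} \label{read}
x_j(\beta) \sim y_\kappa \ \text{ in } T_j, \qquad x_i(\alpha) \sim s_\kappa(y_\kappa) \ \text{ in } T_i.
\end{equation}

\begin{lemma} One can decide whether a pattern is readable.
\end{lemma}

\begin{proof} Let $X$ be the disjoint union of the graphs $T_1,\ldots,T_k$. Each $s_\kappa$ is a bijection between two sets of oriented edges of $X$, compatible with reversal. Extend it to a permutation of all oriented edges, again compatible with reversal. These permutations generate a finite group of automorphisms of $F(X)$. Once the distributions of faces and the endpoints of all unknown paths are chosen, \eqref{faces} and~\eqref{read} are twisted equations with rational constraints. The choice of extension is irrelevant, since $y_\kappa$ is confined to $S_\kappa$. We conclude by Theorem~4.
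\end{proof}

\begin{proof}[Proof of Theorem~3]
We claim that the matching problem has a solution if and only if some pattern is both readable and accepted by Proposition~1. As there are finitely many patterns, this can be checked.

Suppose that such a pattern exists. Let $h_1,\ldots,h_k$ be a realisation, let $g_1,\ldots,g_k$ be the mapping classes associated with the readings by Lemma~2, and set $f_i=h_ig_i$. Equation~\eqref{real} holds for all edges of $S_\kappa$, since it is automatic for those of $T_0$. Therefore
$$h_i(s_\kappa(y_\kappa))=\phi^r h_j(y_\kappa)$$
up to homotopy in $\Sigma$. By~\eqref{read}, the left hand side represents $f_i(\alpha)$ and the right hand side represents $\phi^r f_j(\beta)$, in the sense prescribed by $\kappa$. For sliding endpoints, we use here that $h_i$, $h_j$ and $\phi$ preserve the collars. Homotopic essential simple arcs or curves are isotopic, so all the conditions~\eqref{cond} are satisfied.

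Conversely, let $f_1,\ldots,f_k$ be a solution. Lemma~3, applied to the system $f_i(C_i)$, gives a straight frame. We write it as $h_i(T_i)$, where $T_i \in \mathcal T$ and $h_i$ fixes $T_0$ pointwise. The word $w(f_i(\gamma))$ is an edge path in $h_i(T_i)$, for each $\gamma \in C_i$. By Lemma~3 and the second item of Lemma~2, applied to $h_i^{-1}f_i$, there is a reading $x_i$ such that $x_i(\gamma)$ is homotopic to $h_i^{-1}(w(f_i(\gamma)))$ in $T_i$.

Given a condition $\kappa$, set $y_\kappa=h_j^{-1}(w(f_j(\beta)))$, omitting the first and the last letter in the case of sliding endpoints. Let $S_\kappa$ be the union of $T_0$ and the edges of $y_\kappa$. By~\eqref{cond} and~\eqref{equiv}, the word $\phi^r h_j(y_\kappa)$ agrees letter by letter with $w(f_i(\alpha))$, with the same omission, and up to a cyclic shift in the case of curves. In particular, for every edge $e$ of $S_\kappa$, the letter $\phi^r h_j(e)$ is an edge of $h_i(T_i)$. Thus equation~\eqref{real} defines an injective morphism $s_\kappa$. The resulting pattern is readable, by construction. It has the straight realisation $h_1,\ldots,h_k$, so it is accepted.
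\end{proof}

Theorem~1 concerns a single deplumbing step. If the answer is positive, a destabilising arc can be found by enumeration. Repeating this, we can reduce any open book to one that provably does not destabilise. However, a step may offer infinitely many choices, and our method does not control the monodromies they lead to. We therefore leave the following question open: can one decide whether a fibre surface is obtained from the disc by Hopf plumbing alone?

\end{document}
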